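\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathrm{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Ch}{Ch}
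\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Elim}{Elim}
\DeclareMathOperator{\coef}{coef}

\begin{document}
\title[Semi-algebraic bases of all homology groups]{Computing semi-algebraic bases of all homology groups of a semi-algebraic set with quasi-polynomial exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\R$ be a real closed field, let $\FF$ be any field, and let $S\subset \R^k$ be defined by a closed formula involving $s$ polynomials of degree at most $d$. We give an algorithm that computes semi-algebraic bases of all the groups $\HH_q(S,\FF)$ with complexity $(sd)^{k^{O(\log k)}}$. If only the degrees $q\le \ell$ are wanted, the complexity is $(sd)^{k^{O(\min(\ell+1,\log k))}}$. This extends a theorem of Basu and Percival from $q=1$ to all $q$. To our knowledge, the best published bound for the whole range, even for the Betti numbers alone, is $(sd)^{2^{O(k)}}$.

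The main step is a filling inequality that is linear in the degree. If a $q$-cycle lies on a $q$-dimensional algebraic set of degree $\delta$ and bounds in $S$, then it bounds in $S$ on a $(q+1)$-dimensional algebraic set of degree at most $\delta\cdot(sd)^{k^{O(\log k)}}$.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $\R$ is a real closed field, $\D\subset\R$ is an ordered domain, and homology has coefficients in an arbitrary fixed field $\FF$. We study the problem of exhibiting, inside a semi-algebraic set $S\subset\R^k$, explicit cycles whose classes form a basis of $\HH_*(S)$.

\subsection{Background and history}
Let $S$ be defined by $s$ polynomials of degree at most $d$. Its Betti numbers are at most $(sd)^{O(k)}$ \cite[Chapter 7]{BPR}. They can be computed, together with representing cycles, from a triangulation, at the cost $(sd)^{2^{O(k)}}$ \cite{SchSh,BPR}.

Better algorithms exist in low degrees. Roadmaps give $\HH_0(S)$ in singly exponential time \cite{Canny,BPR00}. Basu, Pollack and Roy did the same for the first Betti number \cite{BPR08}, and Basu computed the first $\ell$ Betti numbers with complexity $(sd)^{k^{O(\ell)}}$ \cite{B06}. Within that bound Basu and Karisani compute a simplicial model up to degree $\ell$, and matrices of induced maps \cite{BK1,BK2}. Their bases consist of cycles of the model, not of subsets of $S$. When $\ell$ is proportional to $k$ these bounds are again doubly exponential. Numerical algorithms such as \cite{BCL} treat all degrees, but their cost depends on a condition number, which can be infinite. We consider exact algorithms with worst-case bounds.

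\subsection{Model of computation and definition of complexity}
As in \cite{BPR,BP}, the \emph{complexity} of an algorithm counts arithmetic operations and comparisons in $\D$. Our bounds also cover the linear algebra that we perform over the prime field of $\FF$. For a finite set $\cP\subset\D[X_1,\ldots,X_k]$, a \emph{$\cP$-closed formula} is a disjunction of conjunctions of atoms $P\ge0$, $P\le 0$ with $P\in\cP$. The set it defines is called \emph{$\cP$-closed}. We always let $s,d\ge2$ bound the number and the degrees of the members of $\cP$, and we assume $k\geq 2$.

\subsection{Semi-algebraic bases}
\begin{definition}
A \emph{semi-algebraic basis} of $\HH_q(S)$ is a finite tuple $(\Gamma_j)_{j\in J}$ of closed and bounded $q$-dimensional semi-algebraic subsets of $S$, such that $\HH_q(\Gamma_j)\cong\FF$ for each $j$ and the inclusions induce an isomorphism $\bigoplus_j\HH_q(\Gamma_j)\to\HH_q(S)$.
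\end{definition}

The closest earlier result is the following.

\begin{theorem}[Basu and Percival \cite{BP}]\label{thm:BP}
For a $\cP$-closed set $S$, a semi-algebraic basis of $\HH_1(S)$ consisting of simple closed curves can be computed with complexity $(sd)^{k^{O(1)}}$.
\end{theorem}

The extension to higher homology groups is posed there as an open problem.

\section{New results}
For $0\le\ell<k$ put
\[
\lambda=\lambda(k,\ell)=\min(\ell+1,\lceil\log_2k\rceil).
\]

\subsection{Generalization to all homology groups}
\begin{theorem}\label{thm:main}
There is an algorithm that takes as input a $\cP$-closed formula defining $S\subset\R^k$ and an integer $0\le\ell<k$, and outputs quantifier-free formulas over $\D$ defining a semi-algebraic basis of $\HH_q(S)$ for every $q\le\ell$. The members of the basis are points for $q=0$ and simple closed curves for $q=1$. The complexity of the algorithm, and the number and degrees of the output polynomials, are at most
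\[
(sd)^{k^{O(\lambda)}}.
\]
In particular, semi-algebraic bases of all the homology groups of $S$ are computed with complexity $(sd)^{k^{O(\log k)}}$.
\end{theorem}

All implied constants are absolute. The bound is singly exponential for each fixed $\ell$, and $\ell=1$ gives Theorem~\ref{thm:BP}. (For $\ell=1$, \cite{BP} also bounds the complexity of the output curves by $(sd)^{O(k^2)}$; we do not track our exponent that precisely.) Once $\ell$ exceeds $\log_2 k$ the bound stops growing. We do not obtain a singly exponential bound for all degrees at once.

\subsection{Connections with the basic lemma}
Theorem~\ref{thm:main} is deduced from the next statement.

\begin{theorem}\label{thm:carriers}
Given $\cP$ and $0\le \ell<k$, one can compute with complexity $(sd)^{k^{O(\lambda)}}$ algebraic sets
\[
Z^{(0)}\subset\cdots\subset Z^{(\ell+1)}\subset\R^k,\qquad \dim Z^{(q)}\le q,
\]
with the following property. For every field $\FF$, every bounded $\cP$-closed set $S$ and every $q\le\ell$, the map $\HH_q(S\cap Z^{(q)})\to\HH_q(S)$ is surjective and has the same kernel as $\HH_q(S\cap Z^{(q)})\to\HH_q(S\cap Z^{(q+1)})$. The number and degrees of the equations obey the same bound.
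\end{theorem}

Guided by the basic lemma for complex affine varieties \cite{Nori}, Basu and Percival conjectured that one can compute, with complexity $(sd)^{k^{O(\ell)}}$, subsets $Z^{(q)}\subset S$ of dimension at most $q$ with $\HH_j(S,Z^{(q)})=0$ for $j\le q\le\ell$. Theorem~\ref{thm:carriers} does not assert this vanishing, since $S\cap Z^{(q)}$ may have extra homology below degree $q$. Its weaker conclusion is enough for computing bases, and it comes at a much smaller cost when $\ell$ is large.

The same proof gives a filling inequality. The degree of a complex algebraic set is the sum of the degrees of its irreducible components.

\begin{theorem}\label{thm:filling}
Let $S\subset\RR^k$ be a bounded $\cP$-closed set, and let $V\subset\CC^k$ be an algebraic set of dimension at most $q<k$. There is an algebraic set $W\supset V$ with
\[
\dim W\le q+1,\qquad \deg W\le (sd)^{k^{O(\lambda(k,q))}}\deg V,
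\]
such that every class in $\HH_q(S\cap V)$ that vanishes in $S$ already vanishes in $S\cap W$.
\end{theorem}

\subsection{Comparison with roadmaps and other earlier work}
We treat a projection by splitting it into two projections with half as many fiber coordinates. Handling many coordinates in one step is the idea behind the fast roadmap algorithms of Safey El Din and Schost \cite{SaSc} and of Basu and Roy \cite{BR}. Those algorithms control connectivity. To control higher homology we work with coefficients in constructible sheaves. We use the description of the Leray filtration by preimages of skeleta, which rests on Deligne's d\'ecalage \cite{Deligne} and was combined with the basic lemma by Arapura \cite{Arapura}.

Two of our tools are variants of known results. Proposition~\ref{prop:proj} is a form of Basu's singly exponential bound for direct images \cite{B15}, and its method goes back to Basu and Vorobjov \cite{BV}. Proposition~\ref{prop:triv} is close to the parametrized paths of \cite{BPR08}. We prove both in the form needed here. The new ingredient is the linear filling property of Definition~\ref{def:fillable}, together with its behavior under composition (Proposition~\ref{prop:compose}).

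Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:proof} proves Theorems~\ref{thm:main}, \ref{thm:carriers} and \ref{thm:filling}.

\section{Preliminaries}\label{sec:prelim}
We take $\R=\RR$ until the end of Section~\ref{sec:proof}, where the results are transferred to other real closed fields. Unless stated otherwise, sets and triangulations are semi-algebraic, and a \emph{projection} $\RR^b\to\RR^a$ keeps the first $a$ coordinates. We put $\dim\emptyset=-\infty$.

\subsection{Some notation and standard algorithms}
A \emph{family} $\cA$ is a finite set of polynomials over $\D$. Its \emph{size} is $2+\sum_{P\in\cA}(1+\deg P)$, and the size of a formula is that of its family of polynomials. An \emph{$\cA$-stratum} is a connected component of the realization of a sign condition on $\cA$.

The number of variables will always be $k^{O(1)}$. A computation is \emph{cheap} if, on input of size $N$, its complexity and the size of its output are $N^{k^{O(1)}}$. A bounded number of cheap computations in succession is cheap. The following are cheap \cite[Chapters 5, 11, 13, 14 and 16]{BPR}.
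\begin{enumerate}[(i)]
\item Listing the realizable sign conditions on $\cA$, with a sample point in each. A sample point is the value of a tuple of rational functions at a specified real root of a univariate polynomial over $\D$.
\item Eliminating a bounded number of blocks of quantifiers.
\item Describing the connected components of a set by quantifier-free formulas.
\item For $\cA$ on $\RR^{a+1}$, computing a family $\Elim(\cA)$ on $\RR^a$ with the following property. Over each $\Elim(\cA)$-stratum, the real roots of the members of $\cA$ that do not vanish identically form continuous functions $\xi_1<\cdots<\xi_e$. The signs of $\cA$ are constant on their graphs and on the open bands that the graphs delimit.
\end{enumerate}

A statement about $t=(t_1,\ldots,t_r)$ holds \emph{for small $t$} if it holds for all sufficiently small $t_1>0$, all $t_2>0$ sufficiently small in terms of $t_1$, and so on. For a family $\cA$ in variables $(Y,t)$, let $\coef(\cA)$ be the family of all coefficients of its members as polynomials in $t$. For small $t$ one monomial dominates, uniformly on compact subsets of a $\coef(\cA)$-stratum. Hence:
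\begin{equation}\label{eq:coef}
\parbox{0.85\textwidth}{if $A$ is a compact subset of a $\coef(\cA)$-stratum, then for small $t$ the signs of $\cA$ are constant on $A\times\{t\}$.}
\end{equation}

To a realizable sign condition on $\cA$ we attach a pair $(Q,P)$. Here $Q$ is the sum of the squares of the members that vanish, and $P$ is the product of the others. The connected components of the sets $\{Q=0,\,P\ne0\}$ are exactly the $\cA$-strata.

\subsection{Chains with coefficients in a sheaf}
A \emph{sheaf} is a semi-algebraically constructible sheaf of finite-dimensional $\FF$-vector spaces. A \emph{complex} is a bounded complex with such cohomology sheaves. We refer to \cite{KS} for the formalism. For a complex $E$ on $\RR^b$ and a locally closed set $A$, put
\[
\HH_N(A;E)=\HH^N_c(A;E)^*.
\]
These groups have long exact sequences for triangles in $E$, and for closed subsets of $A$. For a projection $\pi$ we have $\HH_N(\pi^{-1}A;E)=\HH_N(A;R\pi_!E)$. Since the cohomology of a sheaf on $A$ vanishes above $\dim A$,
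\begin{equation}\label{eq:trunc}
\HH_N(A;\tau_{\ge u}E)\longrightarrow\HH_N(A;E)\quad\text{is an isomorphism if }\dim A\le N-u.
\end{equation}
We omit signs that depend only on degrees; they can always be absorbed into the chains we choose.

An \emph{$N$-chain} with coefficients in a sheaf $\cF$ is an element of $\HH_N(A\setminus B;\cF)$, where $B\subset A$ are compact, $\dim A\le N$ and $\dim B<N$. Chains are identified under enlargement of $A$ and $B$, and form a vector space $\Ch_N(\cF)$. Concretely, take a triangulation on whose open simplices $\cF$ is constant. A chain assigns to each oriented $N$-simplex an element of the dual stalk, and $\partial$ is the simplicial boundary twisted by the duals of the generization maps. The \emph{support} $|z|$ is the closure of the union of the simplices with non-zero coefficient. It has pure dimension $N$ or is empty.

The chains supported in a compact set $A$ compute $\HH_*(A;\cF)$. If $B\subset A$ are closed sets of any dimension with $|z|\subset A$ and $|\partial z|\subset B$, then $z$ has a class $\langle z\rangle\in\HH_N(A\setminus B;\cF)$. For compact $S$, chains with coefficients in $\FF_S$ are ordinary semi-algebraic chains in $S$.

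Let $E$ be a complex on $\RR^a$, and let $Y'\subset Y$ be compact with $\dim Y\le i$ and $\dim Y'<i$. By \eqref{eq:trunc}, the morphism $\cH^n(E)[-n]\to\tau_{\ge n}E$ induces a natural map
\begin{equation}\label{eq:kappa}
\kappa:\HH_{i+n}(Y\setminus Y';E)\longrightarrow\HH_i(Y\setminus Y';\cH^n(E)).
\end{equation}
Its values are $i$-chains supported in $Y$ with boundary supported in $Y'$. It is an isomorphism when $Y\setminus Y'$ is a union of open $i$-simplices on which the cohomology sheaves of $E$ are constant.

\begin{definition}
Let $\pi:\RR^b\to\RR^a$ be a projection and $z\in\Ch_{i+n}(\cF)$. We say that $z$ \emph{lies over} $Y$ if $\pi|z|\subset Y$, and we put $\rk_\pi z=\dim\pi|z|$. We call $z$ a \emph{$(\pi,i)$-cycle} if $\rk_\pi z\le i$ and $\rk_\pi\partial z<i$. Its \emph{class} is then
\[
[z]_\pi=\kappa\langle z\rangle\in\Ch_i(R^n\pi_!\cF),
\]
computed from $E=R\pi_!\cF$ and any $Y\supset\pi|z|$, $Y'\supset\pi|\partial z|$ as in \eqref{eq:kappa}.
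\end{definition}

\begin{lemma}\label{lem:class}
The class is linear in $z$ and has the following properties.
\begin{enumerate}[(a)]
\item $|[z]_\pi|\subset\pi|z|$ and $\partial[z]_\pi=[\partial z]_\pi$, where $\partial z$ is viewed as a $(\pi,i-1)$-cycle.
\item $[z]_\pi=0$ if $\rk_\pi z<i$, or if $z=\partial w$ with $\rk_\pi w\le i$.
\item For $y\in Y$ outside a set of dimension less than $i$, the slice of $z$ over $y$ is an $n$-cycle in $\pi^{-1}(y)$. Its homology class is the coefficient of $[z]_\pi$ at $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $Y=\pi|z|$. The isomorphism \eqref{eq:trunc} with $u=n$ applies both to $Y\setminus Y'$ in degree $i+n$ and to $Y'$ in degree $i+n-1$. So $\kappa$ commutes with the connecting map. In (b), $\langle z\rangle$ vanishes once $Y$ and $Y'$ are large enough. For (c), apply Hardt's triviality theorem to a triangulation carrying $z$. Over each open $i$-simplex $\sigma$ of a suitable triangulation of $Y$, the chain $z$ is the product of $\sigma$ and its slice, and $\kappa$ is the K\"unneth isomorphism.
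\end{proof}

\subsection{Two partitions}
\begin{proposition}\label{prop:proj}
Given a family $\cA$ on $\RR^b$ and a projection $\pi:\RR^b\to\RR^a$, one can cheaply compute a family $\Proj_a(\cA)$ on $\RR^a$ with the following property. If a sheaf $\cF$ is locally constant on the $\cA$-strata, then every $R^n\pi_!\cF$ is locally constant on the $\Proj_a(\cA)$-strata. The family does not depend on $\FF$, and it contains $\Elim(\cA)$ when $b=a+1$.
\end{proposition}
\begin{proof}
Write points as $(y,x)$ with $y\in\RR^a$. For each pair $(Q,P)$ attached to $\cA$, put $g=P^2/(1+|x|^2)^{1+\deg P}$ and
\[
T_t=\{g\ge t_1,\ Q\le t_2\},\qquad T'_t=T_t\cap\{g=t_1\}.
\]
For $t_1>0$ these sets are proper over $\RR^a$. Call $(y,t)$ \emph{bad} if, at some point of $T_t$ over $y$, the $x$-gradients of the active constraints are linearly dependent. Describe the bad sets by quantifier elimination, and let $\Proj_a(\cA)$ consist of the coefficients in $t$ of the resulting polynomials. Add $\Elim(\cA)$ if $b=a+1$.

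Locally constant sheaves on a stratum are stable under kernels, cokernels and extensions. Filtering $\RR^b$ by the number of vanishing members of $\cA$, we may therefore assume that $\cF$ is the extension by zero of a local system $\cL$ on $X=\{Q=0,\,P\ne0\}$. By constructibility it suffices to show that $R^n\pi_!\cF$ becomes constant on every path $\gamma:[0,1]\to\RR^a$ inside a stratum.

By Sard's theorem, $(\gamma(0),t)$ is not bad for small $t$. By \eqref{eq:coef}, the same then holds along the whole path. Pull everything back to $[0,1]$. By Ehresmann's theorem for manifolds with corners, $(T_t,T_t')$ is a locally trivial family of pairs over $[0,1]$. For fixed $t_1$, the sets $T_t$ decrease to the compact set $X\cap\{g\ge t_1\}$ as $t_2\to0$. This set is a neighborhood retract, so $\cL$ extends to $T_t$ for small $t$. Thus restriction from $\HH^*(T_t,T'_t;\cL)$ to any fiber is an isomorphism.

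Pass to the direct limit as $t_2\to0$, and then as $t_1\to0$. We find that restriction from $\HH^*_c(X;\cL)$ to any fiber of $X\to[0,1]$ is an isomorphism. Hence the direct images on $[0,1]$ are constant.
\end{proof}

\begin{proposition}\label{prop:triv}
Given a family $\cA$ on $\RR^b$, one can cheaply compute a family $\cA^\natural\supset\cA$ such that every loop in an $\cA^\natural$-stratum is null-homotopic in the $\cA$-stratum containing it.
\end{proposition}
\begin{proof}
We treat each pair $(Q,P)$ separately and take the union of the resulting families with $\cA$. Let $X=\{Q=0,\,P\ne0\}$, $N=b+2$, $z=(x,u,v)\in\RR^N$ and $t=(t_0,\ldots,t_N)$. Put
\[
F=Q(x)+(uP(x)-1)^2,\qquad f_1=F+t_1(t_0|z|^2-1).
\]
Given $f_1,\ldots,f_r$ with $r<N$, each $r\times r$ minor $J$ of their Jacobian matrix in $z$ gives a choice $f_{r+1}=J^2-t_{r+1}$. There are at most $2^{N^2}$ sequences of choices, and the degrees grow by a factor $2^{O(N)}$ in total.

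Write $W_r=\{f_1=\cdots=f_r=0\}$. For small $t$, every $W_r$ is compact and $df_1,\ldots,df_r$ are independent along it. For $r=1$ this is clear on the sphere $t_0|z|^2=1$, where $F$ and $dF$ vanish at points of $W_1$. Inside the sphere it follows from Sard's theorem for $F/(1-t_0|z|^2)$. The inductive step is Sard's theorem for $J^2$ on $W_r$. In particular $W_N$ is finite. By compactness we may also assume that at each point of $W_r$, $r<N$, some minor satisfies $J^2>t_{r+1}$.

To $x\in X$ we attach points $z_r\in W_r$. Let $z_1=(x,1/P(x),v)$ with $v\ge0$ and $t_0|z_1|^2=1$. This is defined on any given compact subset of $X$ when $t_0$ is small. Given $z_r$, take the first minor $J$ with $J(z_r)^2>t_{r+1}$. The $N-r$ coordinates that do not index columns of $J$ are local coordinates on $W_r\cap\{J\neq0\}$. Increase the first of them at unit speed, keeping the others fixed, until $J^2=t_{r+1}$. This takes a finite time because $W_r$ is compact. The endpoint is $z_{r+1}$.

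Let $\cB_r$ be the family in the variables $(x,t,z_1,\ldots,z_r)$ consisting of the polynomials that define $z_1$, the polynomials $f_j(z_j)$ and $f_{j+1}(z_j)$ for all sequences of choices, and the coordinates of the differences $z_{j+1}-z_j$. Let $\cB_r'$ be the family given by Proposition~\ref{prop:proj} for the projection to $(x,t)$. We output the union of the families $\coef(\cB'_r)$. This is a cheap computation.

Let $\gamma$ be a loop in a stratum contained in $X$, and take $t$ small. By \eqref{eq:coef}, the loop $(\gamma,t)$ lies in one stratum of each $\cB'_r$. Fix a parameter value $\nu_0$. We use the following observation.
\begin{itemize}
\item[$(*)$] Let $G$ be a locally closed union of $\cB_r$-strata, and let $p$ be an isolated point of its fiber over $(\gamma(\nu_0),t)$. For every small ball $U$ about $p$ and all $\nu$ near $\nu_0$, the fiber over $(\gamma(\nu),t)$ meets $U$ in a non-empty connected set.
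\end{itemize}
Indeed, near $\nu_0$ the part of $G$ in $U$ is open, closed and proper over the parameter interval. So it gives a direct summand of the locally constant sheaf $R^0\pi_!\FF_G$, and this summand has rank one at $\nu_0$.

Let $p_r(\nu)=(z_1,\ldots,z_r)$ be the tuple attached to $\gamma(\nu)$. We show by induction on $r$ that $p_r$ is continuous at $\nu_0$ and uses the same minors for all nearby $\nu$. The case $r=1$ is clear. Let $G_r$ be defined by the conditions on $z_1$, the equations $f_j(z_j)=0$, and the equalities of the coordinates kept fixed, all for the minors used at $\nu_0$. Any attached tuple using these minors is isolated in its fiber of $G_r$, because $J^2$ is analytic and non-constant along each trajectory.

Assume the assertion for $r$. By $(*)$, $p_r(\nu)$ is the only point of its fiber of $G_r$ near $p_r(\nu_0)$. Applying $(*)$ to the $\cB_r$-stratum of $p_r(\nu_0)$ shows that $p_r(\nu)$ stays in that stratum. So the next minor does not change. Now $(*)$ for $G_{r+1}$ gives points $(p_r(\nu),z')$ of $G_{r+1}$ with $z'\to z_{r+1}(\nu_0)$ as $\nu\to\nu_0$. By the implicit function theorem, $z'$ lies on the trajectory from $z_r(\nu)$. Hence the stopping time is upper semicontinuous at $\nu_0$. As a first hitting time it is also lower semicontinuous. This completes the induction.

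The trajectories thus deform the loop $z_1\circ\gamma$, inside $W_1$, to a loop in the finite set $W_N$. Finally, $F\le t_1$ on $W_1$. So for small $t$, the image of $W_1$ in $(x,u)$-space lies in a neighborhood that retracts onto $\{F=0\}\cong X$. Therefore $\gamma$ is null-homotopic in $X$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:carriers} and \ref{thm:filling}}\label{sec:proof}

\subsection{Outline of the proofs}
There are two steps.
\begin{enumerate}[Step 1.]
\item We fix a finite set of hypersurfaces and consider three operations on varieties: taking a cylinder, projecting, and intersecting with one of the fixed hypersurfaces. A round of these operations multiplies the total degree by a fixed factor, because two varieties produced along the way are never intersected with each other. We show that $k^{O(\log(\ell+2))}$ rounds suffice to represent any homology class and to fill any boundary. The statement is proved fiberwise for a projection. It is elementary when the fibers are lines, and composing two projections multiplies the number of rounds by only $O((\ell+2)^2)$. Repeated halving reaches $\RR^k\to\RR^0$ in $\lceil\log_2k\rceil$ levels. This gives Theorems~\ref{thm:carriers} and \ref{thm:filling}.
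\item By Theorem~\ref{thm:carriers}, only the top two homology groups of $S\cap Z^{(q+1)}$ and the top group of $S\cap Z^{(q)}$ are involved in $\HH_q(S)$. We compute them from connected components and incidence numbers.
\end{enumerate}

\subsection{Implementing Step 1: computing carriers}

\subsubsection{Collections of varieties}
We give $\cP$ \emph{depth} $0$. If $\cA$ is a family of depth $j$ on $\RR^b$ and $a<b$, we give $\Proj_a(\cA)$ depth $j+1$. Put
\[
h=\min(2\ell+3,\lceil\log_2k\rceil)+2=O(\lambda).
\]
Let $\cQ_b$ be the union of the $\cA^\natural$, over all families $\cA$ of depth at most $h$ on the spaces $\RR^a$ with $a\le b$. There are at most $(k+1)^h$ such families. So the $\cQ_b$ are computed with complexity $(sd)^{k^{O(\lambda)}}$, and
\begin{equation}\label{eq:Delta}
\Delta:=3+\sum_{Q\in\cQ_k}\deg Q\le(sd)^{k^{O(\lambda)}}.
\end{equation}

A sheaf on $\RR^b$ has \emph{depth at most $j$} if it has bounded support and is locally constant on the strata of a family of depth at most $j$ on $\RR^b$. It is \emph{tame} if it is constant on every $\cQ_b$-stratum. By Proposition~\ref{prop:proj}, a higher direct image raises the depth by at most one. By Proposition~\ref{prop:triv}, sheaves of depth at most $h$ are tame.

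\begin{definition}
A \emph{collection} $\cV$ is a finite set of irreducible closed subvarieties of the spaces $\CC^0,\ldots,\CC^k$. Its degree is the sum of their degrees. We obtain $\cV^{+}$ from $\cV$ by adding, for each member $V\subset\CC^b$:
\begin{itemize}
\item the cylinder $V\times\CC$, if $b<k$;
\item the Zariski closure of the projection of $V$ to $\CC^{b-1}$, if $b>0$;
\item the irreducible components of $V\cap\{Q=0\}$, for all $Q\in\cQ_b$.
\end{itemize}
We write $\cV^{+L}$ for the $L$-th iterate. An $N$-chain $z$ on $\RR^b$ is \emph{supported by} $\cV$ if $|z|$ lies in the union of the $N$-dimensional members of $\cV$ in $\CC^b$. It is \emph{carried by} $\cV$ if both $z$ and $\partial z$ are supported by $\cV$.
\end{definition}

The chains carried by $\cV$ form a subcomplex. Linear projections do not increase degrees, so B\'ezout's inequality \cite{Heintz} gives
\begin{equation}\label{eq:bezout}
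\deg\cV^{+L}\le\Delta^L\deg\cV .
\end{equation}

\begin{lemma}\label{lem:control}
Let $z$ be an $N$-chain on $\RR^b$ with coefficients in $\cF$.
\begin{enumerate}[(a)]
\item Suppose $z$ is a $(\pi,i)$-cycle carried by $\cV$. Then every $i$-chain $\gamma$ with $|\gamma|\subset\pi|z|$ and $|\partial\gamma|\subset\pi|\partial z|$ is carried by $\cV^{+k}$.
\item Suppose $z$ is supported by $\cV$. In a sufficiently fine triangulation, let $\sigma'$ be a facet of an $N$-simplex $\sigma$ of $|z|$. Then either $\sigma'$ lies in an $(N-1)$-dimensional member of $\cV^+$, or $\sigma$ and $\sigma'$ lie in the same $\cQ_b$-stratum.
\item Suppose $\cF$ and $\cG$ are tame, and a linear map $\varphi_T:\cF_T^*\to\cG_T^*$ of dual stalks is given for each $\cQ_b$-stratum $T$. If $z$ is carried by $\cV$, then the chain $\varphi z$, obtained by applying these maps to the coefficients, is carried by $\cV^+$.
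\item Suppose $\cF'\to\cF\to\cF''$ is an exact sequence of tame sheaves, and $z$ is carried by $\cV$ and maps to zero in $\Ch_N(\cF')$. Then $z$ is the image of a chain in $\Ch_N(\cF'')$ that is carried by $\cV^+$ and has support in $|z|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a triangulation adapted to $z$, to $\cQ_b$, and to the real points of the members of $\cV^+$. Each $N$-simplex $\sigma$ of $|z|$ lies in an $N$-dimensional member $V$ of $\cV$, and is Zariski dense in it.

(a) The Zariski closure of $\pi V$ belongs to $\cV^{+k}$ and has dimension $\dim\pi\sigma\le i$. These closures cover $|\gamma|$. Since $|\gamma|$ has pure dimension $i$, those of dimension $i$ already cover it. The same argument applies to $\partial z$ and $\partial\gamma$.

(b) We have $\sigma'\subset V$. If some $Q\in\cQ_b$ vanishes on $\sigma'$ but not on $V$, the first alternative holds. Otherwise each $Q$ either vanishes on $V$ or has no zero on $\sigma'$. Its sign is then constant on the connected set $\sigma\cup\sigma'$.

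(c) We have $|\varphi z|\subset|z|$. By (b), the chains $\partial\varphi z$ and $\varphi\partial z$ agree outside the $(N-1)$-dimensional members of $\cV^+$.

(d) On each stratum the dual stalks form a constant exact sequence of vector spaces. Choose $\varphi_T:\cF_T^*\to(\cF''_T)^*$ to be a section over the image of $(\cF''_T)^*$, and apply (c).
\end{proof}

The next definition is the statement on which we induct.

\begin{definition}\label{def:fillable}
Let $\cF$ be a sheaf on $\RR^b$ and $\pi:\RR^b\to\RR^a$ a projection. The pair $(\cF,\pi)$ is \emph{$(m,L)$-fillable} if the following hold for every collection $\cV$, every integer $i$, and every compact $Y\subset\RR^a$ with $\dim Y\le i$.
\begin{itemize}
\item[(S)] Let $n\le m$, and let $\gamma\in\Ch_i(R^n\pi_!\cF)$ be carried by $\cV$, with $|\gamma|\subset Y$. Then $\gamma=[z]_\pi$ for some $(\pi,i)$-cycle $z$ over $Y$ carried by $\cV^{+L}$.
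\item[(I)] Let $n<m$, and let $z\in\Ch_{i+n}(\cF)$ be a $(\pi,i)$-cycle over $Y$ carried by $\cV$, with $[z]_\pi=0$. Then $\rk_\pi(z-\partial w)<i$ for some chain $w$ over $Y$ carried by $\cV^{+L}$.
\end{itemize}
\end{definition}

It is essential that $L$ does not depend on $\cV$. This lets us apply (S) and (I) repeatedly to their own output, with costs that add.

\subsubsection{Filling along one coordinate}
\begin{proposition}\label{prop:line}
If $\cF$ has depth at most $h-1$ on $\RR^{a+1}$ and $\pi:\RR^{a+1}\to\RR^a$, then $(\cF,\pi)$ is $(m,O(k))$-fillable for every $m$.
\end{proposition}
\begin{proof}
Let $\cF$ be locally constant on the strata of a family $\cA$ of depth at most $h-1$. Let $T$ be a $\cQ_a$-stratum. Over $T$ the cylinder splits into the graphs and bands of $\cA$. These extend over the $\Proj_a(\cA)$-stratum containing $T$, in which all loops of $T$ contract. So $\cF$ is constant on each graph and band over $T$. It vanishes on the two outer bands, because its support is bounded. Each $\cQ_{a+1}$-stratum lies in a single graph or band.

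Let $E^T_0$ and $E^T_1$ be the direct sums of the dual stalks of $\cF$ over the graphs and over the bands, respectively. The cellular boundary $d_T:E_1^T\to E_0^T$ of a fiber does not depend on the point of $T$. Its cokernel and kernel are the dual stalks on $T$ of $R^0\pi_!\cF$ and $R^1\pi_!\cF$. The other direct images vanish.

For $n=0,1$, let $\cE_n$ be the direct sum over $T$ of the constant sheaves on $T$ with stalk $(E_n^T)^*$, extended by zero. It is tame. For $\eta\in\Ch_i(\cE_n)$, define $\hat\eta\in\Ch_{i+n}(\cF)$ by replacing each simplex with the parts of the graphs ($n=0$) or bands ($n=1$) above it, with the given coefficients. Then $\hat\eta$ lies over $|\eta|$.

If $\eta$ is supported by $\cV$, then $\hat\eta$ is supported by $\cV^{+2}$. Indeed, a band lies in a cylinder, and a graph lies in the intersection of that cylinder with a member of $\cA$ not vanishing on it. By Lemma~\ref{lem:control}(b), $\partial\hat\eta$ agrees with $\widehat{\partial\eta}$ outside the $(i+n-1)$-dimensional members of $\cV^{+3}$. So if $\eta$ is carried by $\cV$, then $\hat\eta$ is carried by $\cV^{+3}$.

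\emph{Proof of (S).} Apply to the coefficients of $\gamma$ a linear section $\operatorname{coker}d_T\to E_0^T$ if $n=0$, or the inclusion $\ker d_T\to E_1^T$ if $n=1$. By Lemma~\ref{lem:control}(c), the resulting chain $\eta$ is carried by $\cV^+$. By Lemma~\ref{lem:class}(c), $z=\hat\eta$ is a $(\pi,i)$-cycle with class $\gamma$.

\emph{Proof of (I).} If $n\ne0$, an $n$-cycle in a line with zero class is zero. So $\rk_\pi z<i$, and we take $w=0$.

Let $n=0$. For a band $B$ over $T$, let $z_B$ be the part of $z$ in $B$, regarded as a chain with constant coefficients $\cF_B^*$. It is carried by $\cV^+$ by Lemma~\ref{lem:control}(c). Push $z_B$ onto the lower graph of $B$ by the vertical linear homotopy, which is proper over $T$. Let $w_B$ be the track of this homotopy, regarded as an $(i+1)$-chain with coefficients in $\cF$. It lies over $Y$ and is supported by $\cV^{+2}$.

Inside $B$, the boundary of $w_B$ consists of $z_B$ and the track of the part of $\partial z_B$ over $T$. This last track is supported by $\cV^{+3}$. Outside $B$, the boundary of $w_B$ is supported by $\cV^{+3}$, by Lemma~\ref{lem:control}(b). Hence $w_B$ is carried by $\cV^{+3}$.

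The generic slices of $z'=z-\sum_B\partial w_B$ are concentrated on the graphs. Project the part of $z'$ in each graph to $\RR^a$, with constant coefficients, and assemble the results into $\eta\in\Ch_i(\cE_0)$. By Lemma~\ref{lem:control}(a) and (c), $\eta$ is carried by $\cV^{+O(k)}$. Also $\rk_\pi(z'-\hat\eta)<i$. As $[z']_\pi=0$, the coefficients of $\eta$ lie in the images of the maps $d_T$. Linear sections of these maps give $\eta'\in\Ch_i(\cE_1)$, and $w=\sum_Bw_B+\widehat{\eta'}$ is as required.
\end{proof}

\subsubsection{Composing two projections}
\begin{proposition}\label{prop:compose}
Let $\RR^b\xrightarrow{\rho}\RR^c\xrightarrow{\theta}\RR^a$ be projections, let $\pi=\theta\rho$, and let $\cF$ have depth at most $h-2$ on $\RR^b$. Suppose that $(\cF,\rho)$ is $(m,L)$-fillable, and that $(R^u\rho_!\cF,\theta)$ is $(m-u,L)$-fillable for $0\le u\le m$. Then $(\cF,\pi)$ is $(m,L')$-fillable, with
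\[
L'=O\bigl((m+1)^2(L+k)\bigr).
\]
\end{proposition}
\begin{proof}
Fix $i$ and $Y\subset\RR^a$. All chains below lie over $Y$. A chain on $\RR^b$ or $\RR^c$ is \emph{negligible} if the image of its support in $\RR^a$ has dimension less than $i$. We write $z\equiv z'$ if $z-z'$ is negligible, and call $z$ a \emph{relative cycle} if $\partial z\equiv0$.

A \emph{step} is one use of a fillability hypothesis or of Lemma~\ref{lem:control}. It costs at most $L+k$ iterations of $\cV\mapsto\cV^+$. Sums and boundaries cost nothing. We must prove (S) and (I) in $O((m+1)^2)$ steps.

\smallskip\noindent\emph{The filtration.}
Put $K=R\rho_!\cF$, $K_u=\tau_{\ge u}K$ and $\cH^u=R^u\rho_!\cF$. The \emph{height} of an $N$-chain $z$ on $\RR^b$ is $\hgt z=N-\rk_\rho z$. Let $\Theta^u$ be the subcomplex of chains with $\hgt z\ge u$ and $\hgt\partial z\ge u$. Every chain lies in $\Theta^0$, and an $(i+n)$-chain of height greater than $n$ is negligible.

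The $N$-chains of $\Theta^u$ are exactly the $(\rho,N-u)$-cycles. Write $[z]_u\in\Ch_{N-u}(\cH^u)$ for their classes. By Lemma~\ref{lem:class}, the map $z\mapsto[z]_u$ commutes with $\partial$, preserves negligibility, and kills chains of height greater than $u$. By Lemma~\ref{lem:control}(a), it takes one step.

For a complex $E$ on $\RR^c$, let $\bH_n(E)$ be the space of $i$-chains supported in $Y$ with coefficients in $R^n\theta_!E$. By \eqref{eq:kappa}, it is the direct limit of the groups $\HH_{i+n}(\Omega;E)$, where $\Omega=\theta^{-1}(Y\setminus Y')$ and $\dim Y'<i$. The triangle $\cH^u[-u]\to K_u\to K_{u+1}$ gives an exact sequence
\begin{equation}\label{eq:les}
\bH_{n+1-u}(\cH^u)\xrightarrow{\delta}\bH_n(K_{u+1})\xrightarrow{\alpha}\bH_n(K_u)\xrightarrow{\beta}\bH_{n-u}(\cH^u)\xrightarrow{\delta}\bH_{n-1}(K_{u+1}).
\end{equation}
By two applications of Proposition~\ref{prop:proj}, all the sheaves $R^n\theta_!\cH^u$ are locally constant on the strata of one family of depth at most $h$. The triangles show that the same is true of the $R^n\theta_!K_u$. So all these sheaves are tame. By Lemma~\ref{lem:control}(d), choosing a preimage in \eqref{eq:les} takes one step.

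Let $z$ be a relative cycle of dimension $N=i+n$ with $\hgt z\ge u$. Take $Y'\supset\pi|\partial z|$ and $A=\rho|z|\cap\Omega$. By \eqref{eq:trunc},
\[
\langle z\rangle\in\HH_N(A;K)\cong\HH_N(A;K_u).
\]
Let $c_u(z)\in\bH_n(K_u)$ be the image of this class. It does not change if we enlarge $Y'$, or enlarge $A$ within dimension $N-u$. So $c_u$ is linear and vanishes on negligible chains. We may compute it with $\pi|z|$ and $\pi|\partial z|$ in place of $Y$ and $Y'$. Hence $|c_u(z)|\subset\pi|z|$ and $|\partial c_u(z)|\subset\pi|\partial z|$, and forming $c_u(z)$ takes one step by Lemma~\ref{lem:control}(a).

\begin{claim}\label{claim:compat}
The maps $c_u$ have the following properties.
\begin{enumerate}[(a)]
\item $c_0(z)=[z]_\pi$, and $c_u(z)=\alpha\, c_{u+1}(z)$ if $\hgt z\ge u+1$.
\item $c_u(\partial w)=0$ for $w\in\Theta^u$.
\item $\beta\, c_u(z)=[[z]_u]_\theta$ for every relative cycle $z\in\Theta^u$.
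\item If $w\in\Theta^u$, $y\in\Theta^{u+1}$ and $\partial w\equiv y$, then $y$ and $[w]_u$ are relative cycles, and $c_{u+1}(y)=\delta\,[[w]_u]_\theta$.
\end{enumerate}
\end{claim}
\begin{proof}
Parts (a) and (c) follow from the definitions. For (c), note that a class in the top degree group $\HH_{N-u}(A;\cH^u)$ is determined by its coefficients on $(N-u)$-simplices.

Let $w$ have dimension $N+1$. For (b), take $A=\rho|w|\cap\Omega$ and $B=\rho|\partial w|\cap\Omega$. Then \eqref{eq:trunc} applies to $A\setminus B$ in degree $N+1$ and to $B$ in degree $N$. So $\langle\partial w\rangle\in\HH_N(B;K_u)$ is the boundary of $\langle w\rangle\in\HH_{N+1}(A\setminus B;K_u)$, and it vanishes in $A$.

For (d), both $\partial y=\partial(y-\partial w)$ and $\partial[w]_u=[\partial w-y]_u$ are negligible. Take $Y'$ so large that $\partial w=y$ over $\Omega$. With $A$ and $B$ as before, we now have $\dim B\le N-u-1$.

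Represent $K_u\to K_{u+1}$ by a surjection of complexes. Dualizing compactly supported sections of Godement resolutions gives chain complexes $M_{u+1}(\cdot)\subset M_u(\cdot)$, increasing in the closed set. They compute homology with coefficients in $K_{u+1}$ and $K_u$, and their quotient computes it for $\cH^u[-u]$. Represent $\langle w\rangle$ by $x\in M_u(A)$ with $\partial x\in M_u(B)$. By \eqref{eq:trunc}, the map $\HH_N(B;K_{u+1})\to\HH_N(B;K_u)$ is an isomorphism. So after changing $x$ by an element of $M_u(B)$, we may assume that $\partial x$ lies in $M_{u+1}(B)$ and represents $\langle y\rangle$ there. Then $x$ is a cycle modulo $M_{u+1}(A)$. Its class in $\HH_{N+1-u}(A;\cH^u)$ agrees with $[w]_u$ outside $B$, and hence equals it. The connecting map sends this class to that of $\partial x$, which proves (d).
\end{proof}

\begin{claim}\label{claim:raise}
Let $u<m$, and let $z\in\Theta^u$ be a relative cycle with $[z]_u\equiv0$. In $O(1)$ steps we obtain $w\in\Theta^u$ and $y\in\Theta^{u+1}$ with $[w]_u=0$ and $z-\partial w\equiv y$.
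\end{claim}
\begin{proof}
Let $N=\dim z$. We use the hypothesis on $\rho$ three times, always in fiber degree $u$.

By (S) there is $z'\in\Theta^u$ over $|[z]_u|$ with $[z']_u=[z]_u$. It is negligible, because $[z]_u$ is. By (I) there is $w$ over $\rho|z|$ such that $y_0=z-z'-\partial w$ satisfies $\rk_\rho y_0\le N-u-1$. Since $\rk_\rho w\le N-u$, we have $w\in\Theta^u$ and $[w]_u=0$.

The chain $\partial y_0=\partial z-\partial z'$ is negligible. It is a $(\rho,N-u-1)$-cycle, and its class is zero by Lemma~\ref{lem:class}(b). By (I) there is $y_1$ over $\rho|\partial y_0|$ with $\rk_\rho(\partial y_0-\partial y_1)<N-u-1$. Then $y_1$ is negligible, and $y=y_0-y_1$ lies in $\Theta^{u+1}$.
\end{proof}

\begin{claim}\label{claim:lift}
Let $u\le n\le m$ and $e\in\bH_{n-u}(\cH^u)$. In $O(1)$ steps we obtain an $(i+n)$-chain $w\in\Theta^u$ and a chain $y\in\Theta^{u+1}$ with
\[
\partial w\equiv y,\qquad [[w]_u]_\theta=e,\qquad c_{u+1}(y)=\delta e .
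\]
\end{claim}
\begin{proof}
By (S) for $(\cH^u,\theta)$ there is a relative cycle $\omega$ on $\RR^c$ with $[\omega]_\theta=e$. By (S) for $\rho$ there is $w_0\in\Theta^u$ over $|\omega|$ with $[w_0]_u=\omega$. If $u=n$, then $\partial w_0$ is negligible, and we take $w=w_0$ and $y=0$. Otherwise $u<m$, and $[\partial w_0]_u=\partial\omega\equiv0$. Claim~\ref{claim:raise} applied to $\partial w_0$ gives $w_1$ and $y$, and we take $w=w_0-w_1$. The last identity is Claim~\ref{claim:compat}(d).
\end{proof}

We now prove the following two statements by descending induction on $u$.
\begin{itemize}
\item[(I$_u$)] If $n<m$ and $z\in\Theta^u$ is a relative $(i+n)$-cycle with $c_u(z)=0$, we can construct $w\in\Theta^u$ with $z\equiv\partial w$.
\item[(S$_u$)] If $n\le m$ and $\gamma\in\bH_n(K_u)$, we can construct a relative cycle $z\in\Theta^u$ with $c_u(z)=\gamma$.
\end{itemize}
Both are trivial for $u>n$: in the first $z$ is negligible, and in the second $\gamma=0$. Assume $u\le n$.

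\smallskip\noindent\emph{Proof of (I$_u$).}
By Claim~\ref{claim:compat}(c), we have $[[z]_u]_\theta=0$. Since $n-u<m-u$, property (I) for $(\cH^u,\theta)$ gives $\omega$ with $[z]_u\equiv\partial\omega$. By (S) for $\rho$, lift $\omega$ to $w_0\in\Theta^u$. Claim~\ref{claim:raise} applied to $z-\partial w_0$ gives $w_1\in\Theta^u$ and $y\in\Theta^{u+1}$ with
\[
z-\partial w_0-\partial w_1\equiv y .
\]
By Claim~\ref{claim:compat}(a) and (b), $\alpha\,c_{u+1}(y)=c_u(z)=0$. In one step choose $e$ with $\delta e=c_{u+1}(y)$. Claim~\ref{claim:lift}, in degree $n+1\le m$, gives $w_2$ and $y_2$ with $\partial w_2\equiv y_2$ and $c_{u+1}(y-y_2)=0$. By (I$_{u+1}$), $y-y_2\equiv\partial w_3$. Take $w=w_0+w_1+w_2+w_3$.

\smallskip\noindent\emph{Proof of (S$_u$).}
Apply Claim~\ref{claim:lift} to $e=\beta\gamma$. We get $w$ and $y$ with $c_{u+1}(y)=\delta\beta\gamma=0$. By (I$_{u+1}$) in degree $n-1$, we have $y\equiv\partial w'$ with $w'\in\Theta^{u+1}$. Then $z_1=w-w'$ is a relative cycle in $\Theta^u$, and $\beta\,c_u(z_1)=e$ by Claim~\ref{claim:compat}(c). In one step choose $\gamma'$ with $\alpha\gamma'=\gamma-c_u(z_1)$. By (S$_{u+1}$), $\gamma'=c_{u+1}(z_2)$. Take $z=z_1+z_2$.

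\smallskip
The proof of (I$_u$) uses $O(1)$ steps and a single call of (I$_{u+1}$). So it takes $O(m+1)$ steps in all. The proof of (S$_u$) then uses $O(m+1)$ steps and a single call of (S$_{u+1}$), so it takes $O((m+1)^2)$ steps. By Claim~\ref{claim:compat}(a), the statements (S$_0$) and (I$_0$) are (S) and (I) for $(\cF,\pi)$.
\end{proof}

\begin{proposition}\label{prop:global}
There is an integer $L=k^{O(\log(\ell+2))}$, depending only on $k$ and $\ell$, with the following property. For every field $\FF$ and every bounded $\cP$-closed set $S$, the pair $(\FF_S,\RR^k\to\RR^0)$ is $(\ell+1,L)$-fillable.
\end{proposition}
\begin{proof}
Build a tree of triples $(\cF,\pi,m)$ with root $(\FF_S,\RR^k\to\RR^0,\ell+1)$. If $\pi:\RR^b\to\RR^a$ has $b-a\ge2$, factor it as $\theta\rho$ through $\RR^c$ with $c=\lfloor(a+b)/2\rfloor$. The children of the triple are then $(\cF,\rho,m)$ and $(R^u\rho_!\cF,\theta,m-u)$ for $0\le u\le m$. The tree has height at most $\lceil\log_2k\rceil$.

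Every sheaf in the tree has the form
\[
R^{u_r}\rho_{r!}\cdots R^{u_1}\rho_{1!}\FF_S,\qquad r\le\lceil\log_2k\rceil,\qquad u_1+\cdots+u_r\le\ell+1 .
\]
At most $\ell+1$ of the $u_j$ are non-zero. Consecutive factors with $u_j=0$ merge, because $R^0\rho'_!R^0\rho_!=R^0(\rho'\rho)_!$. So the depth of the sheaf is at most $\min(r,2\ell+3)\le h-2$.

Proposition~\ref{prop:line} therefore applies at the leaves, and Proposition~\ref{prop:compose} at all other nodes. For an absolute integer constant $c_0$ we may take $L=k\,(c_0(\ell+2)^2)^{\lceil\log_2k\rceil+1}$.
\end{proof}

Since $\ell<k$, we have $\log(\ell+2)=O(\lambda)$. So by \eqref{eq:Delta},
\begin{equation}\label{eq:Lambda}
\Lambda:=\Delta^{(\ell+2)L}\le(sd)^{k^{O(\lambda)}}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Take $\ell=q$, and let $\cV$ consist of the irreducible components of $V$. Let $W$ be the union of the members of $\cV^{+L}$ in $\CC^k$ of dimension at most $q+1$. Every $q$-cycle in $S\cap V$ is carried by $\cV$. Apply (I) of Proposition~\ref{prop:global} with $i=0$, noting that a chain of negative rank is zero. The degree bound follows from \eqref{eq:bezout} and \eqref{eq:Lambda}.
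\end{proof}

\subsubsection{The algorithm}
The sheaves occur only in the proof. The algorithm just iterates $\cV\mapsto\cV^+$. To keep the equations as small as the geometric degrees, it normalizes them after every operation. Let $\KK$ be the fraction field of $\D[\sqrt{-1}]$.

\begin{lemma}\label{lem:closure}
Let $V,V'\subset\CC^b$ be given by equations over $\KK$ of size $\Lambda^{k^{O(1)}}$, and let $a\le b\le k$. Suppose that the Zariski closure $W$ of the projection of $V\setminus V'$ to $\CC^a$ has degree at most $\Lambda$. Then with complexity $\Lambda^{k^{O(1)}}$ one can compute at most $(\Lambda+1)^k$ equations for $W$ over $\KK$, each of degree at most $\Lambda$.
\end{lemma}
\begin{proof}
An algebraic set of degree at most $\Lambda$ is the zero set of the polynomials of degree at most $\Lambda$ that vanish on it \cite{Heintz}. We maintain a $\KK$-space $U$ of polynomials of degree at most $\Lambda$ whose complex span contains all those vanishing on $W$. Initially $U$ is the full space.

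By sampling in $\RR^{2b}$, test whether every member of a basis of $U$ vanishes on $V\setminus V'$. If so, output this basis. Otherwise we obtain a point of $V\setminus V'$ at which some member of $U$ is non-zero. This point is the value of a tuple $\varphi$ of rational functions over $\KK$ at a root of some $p\in\KK[T]$. Using greatest common divisors, replace $p$ by the square-free factor whose roots are exactly those at which $\varphi$ is defined and takes a value in $V\setminus V'$. Impose on $U$ the linear conditions $f\circ\varphi\equiv0\pmod p$. This preserves the invariant and lowers $\dim U$. So there are at most $(\Lambda+1)^k$ rounds.
\end{proof}

\begin{algorithm}[Carriers]\label{alg:carriers}\leavevmode

\noindent\textbf{Input:} $\cP$ and $\ell$.

\noindent\textbf{Output:} Equations for sets $Z^{(0)},\ldots,Z^{(\ell+1)}$ as in Theorem~\ref{thm:carriers}.

\noindent\textbf{Procedure:}
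\begin{enumerate}[1.]
\item Compute the families $\cQ_b$.
\item Starting from $\cV_0=\{\CC^0\}$, compute $\cV_0^{+j}$ for $j\le(\ell+2)L$. For each $b$ and $n$, store equations for the union of the $n$-dimensional members in $\CC^b$.
\item Let $Z^{(q)}$ be the set of real points of the members of $\cV_0^{+(q+1)L}$ in $\CC^k$ of dimension at most $q$.
\end{enumerate}

\noindent\textbf{Complexity:} $(sd)^{k^{O(\lambda)}}$.
\end{algorithm}

\begin{proof}[Proof of correctness]
Apply Proposition~\ref{prop:global} with $i=0$. By (S), every class in $\HH_q(S)$ is represented by a cycle carried by $\cV_0^{+L}$. This cycle lies in $S\cap Z^{(q)}$. Any $q$-cycle in $S\cap Z^{(q)}$ is carried by $\cV_0^{+(q+1)L}$. If it bounds in $S$, then by (I) it bounds a chain carried by $\cV_0^{+(q+2)L}$. That chain lies in $S\cap Z^{(q+1)}$.
\end{proof}

\begin{proof}[Complexity analysis]
We explain how to perform one iteration without factoring polynomials. Let $V\subset\CC^b$ be a stored set of pure dimension $n$, and let bars denote Zariski closure. The cylinder over $V$ has the same equations. The new components produced by $Q\in\cQ_b$ make up
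\[
\overline{V\setminus\{Q=0\}}\cap\{Q=0\},
\]
which is empty or of pure dimension $n-1$.

For the projection, the set $Y=\{y:\{y\}\times\CC\subset V\}$ is defined by the coefficients of the equations of $V$ in the last variable. Then $V_1=\overline{V\setminus(Y\times\CC)}$ is the union of the components of $V$ that are not cylinders, and $V_2=\overline{V\setminus V_1}$ is the union of the others. The closures of their projections have pure dimensions $n$ and $n-1$, respectively.

Unions are formed two at a time, by multiplying equations. By \eqref{eq:bezout}, all the sets we store have degree at most $\Lambda$. So Lemma~\ref{lem:closure} computes each closure and normalizes each intersection and union. The total complexity is $\Lambda^{k^{O(1)}}$, and \eqref{eq:Lambda} gives the stated bound.
\end{proof}

\subsection{Implementing Step 2: proofs of Theorems~\ref{thm:main} and \ref{thm:carriers}}

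\subsubsection{Sheets and incidence numbers}
For $I\subset\{1,\ldots,k\}$, let $\pi_I$ be the projection to the coordinates in $I$.

\begin{lemma}\label{lem:sheets}
Let $B\subset A\subset\RR^k$ be compact, with $\dim A\le n$ and $\dim B<n$.
\begin{enumerate}[(a)]
\item One can cheaply compute a compact set $A'$ with $B\subset A'\subset A$ and $\dim A'<n$, together with the connected components of $A\setminus A'$, so that the following holds. Each component is a $C^1$ manifold on which some $\pi_I$ with $|I|=n$ is a local diffeomorphism.
\item Call these components the \emph{sheets} of $A$, and orient each by the first such $\pi_I$. They form a basis of $\HH_n(A,A')$. If $A''$ is obtained from $A'$ in the same way, one can cheaply compute the matrix of $\partial:\HH_n(A,A')\to\HH_{n-1}(A',A'')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $|I|=n$, let $U_I$ be the set of points near which $A$ is the graph of a $C^1$ map on an open subset of $\RR^I$. It is open in $A$, and is defined by a formula with a bounded number of quantifier blocks and $O(k^2)$ variables. Let $A'$ be the union of $B$, of $A\setminus\bigcup_IU_I$, and of the frontiers of the $U_I$ in $A$. This is a compact set of dimension less than $n$. Each component of $A\setminus A'$ lies in some $U_I$.

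(b) The sheets are connected oriented manifolds, so they form a basis. Let $M'$ be a sheet of $A'$, oriented by $\pi_J$. For $x\in M'$ and $r>0$, let $U$ be the closed ball of radius $r$ about $x$ in the affine space $\pi_J^{-1}(\pi_Jx)$. It is transversal to $M'$ at $x$. By Sard's theorem there are $x$ and $r$ such that $U\cap A'=\{x\}$ and the sphere $\partial U$ is transversal to $A\setminus A'$. These are first-order conditions with a bounded number of blocks, so we find such a pair by elimination and sampling.

For a sheet $M$ of $A$, the coefficient of $M'$ in $\partial M$ is the intersection number of $\partial M$ with $U$, when $U$ is suitably oriented. Up to a fixed sign, this equals the intersection number of $M$ with $\partial U$. The positive and the negative points of $M\cap\partial U$ form two finite sets, distinguished by the sign of a determinant of tangent vectors. Both are again defined with a bounded number of blocks, so their points can be counted cheaply.
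\end{proof}

\subsubsection{Algorithm for computing the bases}
\begin{algorithm}[Homology bases]\label{alg:basis}\leavevmode

\noindent\textbf{Input:} $\cP$, a $\cP$-closed formula defining $S$, and $\ell$.

\noindent\textbf{Output:} Semi-algebraic bases of $\HH_0(S),\ldots,\HH_\ell(S)$.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item In the variables $(Y,X)$, compute $\Proj_1(\cP\cup\{|X|^2-Y\})$. By Cauchy's bound, find $r>0$ in the fraction field of $\D$ exceeding all real roots of its non-zero members. Replace $S$ by $S\cap\{|x|^2\le r\}$, and add the corresponding polynomial to $\cP$.
\item Run Algorithm~\ref{alg:carriers}. Then perform the remaining lines for each $q\le\ell$.
\item Apply Lemma~\ref{lem:sheets} to $A_{q+1}=S\cap Z^{(q+1)}$ and $B=S\cap Z^{(q)}$, obtaining $A_q$. Apply it twice more with $B=\emptyset$, obtaining $A_{q-1}$ and $A_{q-2}$. With $E_n=\HH_n(A_n,A_{n-1})$, compute the matrices of $E_{q+1}\to E_q\to E_{q-1}$.
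\item Let $N_q\subset E_q$ be the space of cycles that involve only sheets contained in $Z^{(q)}$. Compute its basis in reduced echelon form. Select a subset $(z_j)_{j\in J}$ that maps to a basis of $N_q/(N_q\cap\partial E_{q+1})$.
\item For $j\in J$, output a formula for the closure $\Gamma_j$ of the union of the sheets that occur in $z_j$.
\end{enumerate}

\noindent\textbf{Complexity:} $(sd)^{k^{O(\lambda)}}$.
\end{algorithm}

\begin{proof}[Proof of correctness]
Consider line 1. The set $\{(y,x):x\in S,\ |x|^2\le y\}$ is proper over the $y$-axis. By Proposition~\ref{prop:proj}, the direct images of its constant sheaf are constant on $[r,r']$ for every $r'>r$. So the fiber over $r$ includes into the part over $[r,r']$ as a homology equivalence. That part deformation retracts onto the fiber over $r'$. Letting $r'\to\infty$, we see that $S\cap\{|x|^2\le r\}\hookrightarrow S$ is a homology equivalence.

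For reasons of dimension, $\HH_q(A_q)=\ker(E_q\to E_{q-1})$, and $N_q=\HH_q(S\cap Z^{(q)})$. The kernel of $\HH_q(A_q)\to\HH_q(A_{q+1})$ is $\partial E_{q+1}$. The correctness of Algorithm~\ref{alg:carriers} therefore gives
\[
\HH_q(S)\cong N_q/(N_q\cap\partial E_{q+1}),
\]
and the classes of the $z_j$ form a basis.

A vector of $N_q$ is determined by its pivot coordinates, and $z_j$ has exactly one non-zero pivot coordinate. So every cycle supported in $\Gamma_j$ is a multiple of $z_j$, that is, $\HH_q(\Gamma_j)=\FF z_j$. For $q=0$ this says that $\Gamma_j$ is a point. For $q=1$, the graph $\Gamma_j$ contains a simple closed curve. The fundamental cycle of that curve is a multiple of $z_j$, so the curve is all of $\Gamma_j$.
\end{proof}

\begin{proof}[Complexity analysis]
Line 1 is cheap. For each $q$, lines 3--5 apply a bounded number of cheap computations to the output of Algorithm~\ref{alg:carriers}, together with Gaussian elimination over the prime field of $\FF$. So the bound for Algorithm~\ref{alg:carriers} is raised to a power $k^{O(1)}$, which does not change its form.
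\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:carriers}]
For $\R=\RR$, the theorems follow from the analysis of Algorithms~\ref{alg:carriers} and \ref{alg:basis}. Both algorithms make sense over any real closed field.

Fix $k,s,d,\ell$, the field $\FF$, and the Boolean form of the formula. Each algorithm is then a finite tree that branches on the signs of integer polynomials in the input coefficients. Along each branch, the output coefficients are rational functions of the input coefficients. Thus the input and output sets form semi-algebraic families defined over $\mathbb{Q}$.

Apply Hardt's triviality theorem over the real algebraic numbers. It partitions the space of inputs into finitely many sets, over each of which all these families are simultaneously trivial. By the Tarski--Seidenberg principle the trivializations extend to $\R$. Each set of the partition contains a real algebraic input, and for that input the conclusions have been proved. Hence they hold for all inputs over $\R$.
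\end{proof}

\section{Conclusion and open problems}
Semi-algebraic bases of all homology groups, over any field, can be computed with an exponent that is quasi-polynomial in the dimension. The natural goal is a polynomial exponent, and our argument falls short of it in two places. Each of the $\log k$ levels of the recursion multiplies the exponent of the auxiliary families by $k^{O(1)}$, through Proposition~\ref{prop:proj}. Each level also multiplies the number of rounds by up to $k^{O(1)}$, through Proposition~\ref{prop:compose}. Both losses would have to be removed.

We also ask whether Theorem~\ref{thm:filling} holds with integer coefficients. Our proof needs a field, in order to choose the linear sections in Lemma~\ref{lem:control}(d) and Proposition~\ref{prop:line}.

\begin{thebibliography}{99}
\bibitem{Arapura} D. Arapura, \emph{The Leray spectral sequence is motivic}, Invent. Math. 160 (2005).
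\bibitem{B06} S. Basu, \emph{Computing the first few Betti numbers of semi-algebraic sets in single exponential time}, J. Symbolic Comput. 41 (2006).
\bibitem{B15} S. Basu, \emph{A complexity theory of constructible functions and sheaves}, Found. Comput. Math. 15 (2015); arXiv:1309.5905.
\bibitem{BK1} S. Basu and N. Karisani, \emph{Efficient simplicial replacement of semi-algebraic sets}, arXiv:2009.13365.
\bibitem{BK2} S. Basu and N. Karisani, \emph{Computing the homology functor on semi-algebraic maps and diagrams}, arXiv:2207.10497.
\bibitem{BP} S. Basu and S. Percival, \emph{Efficient computation of a semi-algebraic basis of the first homology group of a semi-algebraic set}, arXiv:2107.08947.
\bibitem{BPR00} S. Basu, R. Pollack and M.-F. Roy, \emph{Computing roadmaps of semi-algebraic sets on a variety}, J. Amer. Math. Soc. 13 (2000).
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.
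\bibitem{BPR08} S. Basu, R. Pollack and M.-F. Roy, \emph{Computing the first Betti number of a semi-algebraic set}, Found. Comput. Math. 8 (2008).
\bibitem{BR} S. Basu and M.-F. Roy, \emph{Divide and conquer roadmap for algebraic sets}, Discrete Comput. Geom. 52 (2014).
\bibitem{BV} S. Basu and N. Vorobjov, \emph{On the number of homotopy types of fibres of a definable map}, J. London Math. Soc. 76 (2007).
\bibitem{BCL} P. B\"urgisser, F. Cucker and P. Lairez, \emph{Computing the homology of basic semialgebraic sets in weak exponential time}, J. ACM 66 (2019).
\bibitem{Canny} J. Canny, \emph{Computing roadmaps of general semi-algebraic sets}, Comput. J. 36 (1993).
\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{Heintz} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983).
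\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.
\bibitem{Nori} M. V. Nori, \emph{Constructible sheaves}, in Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002; arXiv:1808.02417.
\bibitem{SaSc} M. Safey El Din and \'E. Schost, \emph{A baby steps/giant steps probabilistic algorithm for computing roadmaps in smooth bounded real hypersurface}, Discrete Comput. Geom. 45 (2011).
\bibitem{SchSh} J. T. Schwartz and M. Sharir, \emph{On the ``piano movers'' problem. II}, Adv. in Appl. Math. 4 (1983).
\end{thebibliography}
\end{document}
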